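\documentclass{amsart}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3.2cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dm}{\,d\mathfrak{m}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The partitioning problem in curvature-dimension spaces]{On the partitioning problem in convex domains\\ and curvature-dimension spaces}
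\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the isoperimetric profile of any $\CD(\kappa,N)$ space, $1<N\le\infty$, satisfies the sharp inequality $-II''\ge\kappa+(I')^2/(N-1)$. In particular, $I^{N/(N-1)}$ is concave when $\kappa\ge0$. The distance may be asymmetric, geodesics may branch, the measure may be infinite or collapsed, and minimizers need not exist. This covers anisotropic perimeters in arbitrary convex domains, settles a conjecture and a question of Antonelli, Pasqualetto, Pozzetta and Semola, and gives the L\'evy--Gromov--Milman inequality without non-branching or symmetry assumptions. The main tool is a gradient bound for a phase transition problem, obtained by optimal transport.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{partitioning problem} asks for the least perimeter $I(v)$ of a set of volume $v$ in a given space. The function $I$ is the \emph{isoperimetric profile}, and the sets attaining it are the \emph{isoperimetric regions}. The profile can rarely be computed, and much of what is known about it comes from its concavity properties.

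For a smooth bounded convex domain $\Omega\subset\R^{n+1}$, Sternberg and Zumbrun~\cite{sz} showed that $I$ is concave, and Kuwert~\cite{kuwert} that $I^{(n+1)/n}$ is concave. Non-smooth and unbounded domains were treated by Milman~\cite{milman09} and by Leonardi, Ritor\'e and Vernadakis~\cite{lrv}. Our starting point is a theorem of Rosales~\cite[Thm.~5.3]{rosales}: the function $I^{(n+1)/n}$ is still concave when $\Omega$ is bounded and convex and the perimeter is the anisotropic one defined by an arbitrary convex body $K$. His proof uses the existence and regularity of minimizers and a second variation formula.

These results are instances of the differential inequality
\begin{equation}\label{eq:main}
-I\,I''\ge\kappa+\frac{(I')^2}{N-1},
\end{equation}
where $\kappa$ is a lower bound for the Ricci curvature, $N$ is an upper bound for the dimension, and the last term vanishes if $N=\infty$. Equality holds in round spheres, in convex cones and in Gauss space. On compact manifolds the inequality goes back to Bavard and Pansu~\cite{bp} and Bayle~\cite{bayle}. The most general version we know is due to Antonelli, Pasqualetto, Pozzetta and Semola~\cite{apps}. It concerns $\RCD(\kappa,N)$ spaces with $N<\infty$, whose measure is $\mathcal H^N$ and whose unit balls have volume bounded from below. These authors conjectured \eqref{eq:main} for $\RCD(\kappa,\infty)$ spaces \cite[Conj.~1.3]{apps}. They also asked whether \eqref{eq:main}, and the Laplacian comparison for the distance from an isoperimetric region, hold in $\CD(\kappa,N)$ spaces, possibly assuming that these are essentially non-branching \cite[Question~1.4]{apps}. They noted that the problem had not been studied even for smooth Finsler manifolds. The anisotropic problem suggests that no extra assumption is needed. Indeed, the distance induced by $K$ is Riemannian only for centered ellipsoids, it may be asymmetric, and its geodesics branch when $K$ is not strictly convex.

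In Theorem~\ref{th:main} we prove \eqref{eq:main}, in the viscosity sense, for \emph{every} $\CD(\kappa,N)$ space with $\kappa\in\R$ and $1<N\le\infty$. The weaker reduced condition $\CD^*(\kappa,N)$ is enough. We assume nothing about compactness, branching, the volume of balls or the existence of minimizers, and we allow asymmetric distances with finite reversibility constant. The sharp Laplacian comparison for isoperimetric regions is Theorem~\ref{th:regions}. In Corollary~\ref{cor:convex} we extend the theorem of Rosales to all convex domains, bounded or not, and to densities with a concave power.

We also obtain Milman's sharp form~\cite{milman15} of the L\'evy--Gromov and Bakry--Ledoux inequalities in all these spaces (Corollary~\ref{cor:lg}). It was known for essentially non-branching spaces with $N<\infty$ by Cavalletti and Mondino~\cite{cm}, and the Gaussian case in $\RCD(\kappa,\infty)$ spaces is due to Ambrosio and Mondino~\cite{am}. On irreversible Finsler manifolds Ohta~\cite{ohta-needle} proved it up to a factor equal to the reversibility constant. He conjectured that this factor can be removed, and removed it in the Gaussian case~\cite{ohta-bl}. Our result removes it for all $N>1$. We do not treat $N\le0$.

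Since no regularity theory is available, we approximate the perimeter by a phase transition energy, as in Modica~\cite{modica87}. The key step, Proposition~\ref{prop:obstacle}, shows that an obstacle problem for this energy has a $1$-Lipschitz solution. This is an analogue of Modica's gradient bound~\cite{modica85}. Our proof is an integral form of the two-point maximum principle (see Andrews and Xiong~\cite{ax} for smooth spaces), in which the two points are replaced by two measures and the curvature enters through the convexity of the entropy. The idea of differentiating the entropy to bound Laplacians comes from Gigli~\cite{gigli}. From Mondino and Semola~\cite{ms} and from \cite{apps} we borrow the scheme of proving a dimension-free Laplacian comparison, improving it, and then testing the profile with equidistant sets. Their proofs of the first two steps use the linear heat flow and localization, and ours use neither.

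The paper has four more sections. Section~\ref{sec:prelim} contains definitions and two lemmas on optimal transport. The phase transition problem is studied in Section~\ref{sec:diffuse}, and the Laplacian comparison in Section~\ref{sec:laplace}. Section~\ref{sec:main} contains the main results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Asymmetric distances and perimeter}

Let $d:X\times X\to[0,\infty)$ vanish exactly on the diagonal, satisfy the triangle inequality, and have finite \emph{reversibility constant} $\sup_{x\ne y}d(x,y)/d(y,x)$. The topology, balls, bounded sets and Lipschitz functions are those of the metric $\max\{d(x,y),d(y,x)\}$. However, \emph{$1$-Lipschitz} always means $f(y)-f(x)\le d(x,y)$. We assume that $(X,d)$ is a complete separable length space with more than one point, and we fix $o\in X$. The Borel measure $\m$ is finite on bounded sets and positive on non-empty open sets. The \emph{reverse space} has distance $d(y,x)$.

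The \emph{slope} of a Lipschitz function is
\[
|\nabla f|(x):=\limsup_{y\to x}\max\Big\{\frac{(f(y)-f(x))_+}{d(x,y)},\frac{(f(x)-f(y))_+}{d(y,x)}\Big\}.
\]
It is subadditive and positively homogeneous in $f$. Hence, for $G$ of class $C^1$, we have $|\nabla G(f_1,\dots,f_m)|\le\sum_i\partial_iG\,|\nabla f_i|$ wherever all $\partial_iG\ge0$. A term with $\partial_iG<0$ is handled by replacing $f_i$ with $-f_i$. The \emph{perimeter} of a Borel set $E$ is
\begin{equation}\label{eq:per}
\Per(E):=\inf\Big\{\liminf_j\int|\nabla f_j|\dm\ ;\ f_j:X\to[0,1]\text{ Lipschitz},\ \|f_j-1_{X\setminus E}\|_1\to0\Big\}.
\end{equation}
For symmetric $d$ this is the usual notion, see \cite{adg}. We will use the following elementary facts.
\begin{itemize}
\item[(P1)] $\Per$ is lower semicontinuous for the distance $\m(E\triangle F)$, and $\Per(E)$ equals the perimeter of $X\setminus E$ in the reverse space.
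\item[(P2)] $\Per(E\cap F)+\Per(E\cup F)\le\Per(E)+\Per(F)$. To see this, use $f_jg_j$ and $f_j+g_j-f_jg_j$.
\item[(P3)] If $f$ is Lipschitz and $\m(\{s<f<s+h\})<\infty$ for some $h>0$, then truncating $f$ gives $\Per(\{f\le s\})\le\liminf_{h\to0^+}h^{-1}\int_{\{s\le f\le s+h\}}|\nabla f|\dm$. By differentiation of measures, $\int g(s)\Per(\{f\le s\})\,ds\le\int g(f)|\nabla f|\dm$ for continuous $g\ge0$ with $g(f)\in L^1$.
\item[(P4)] Let $f_j$ be as in \eqref{eq:per}, and let $\chi:X\to[0,1]$ be Lipschitz and equal to $1$ on an open set containing almost all of $E$. Then $\tilde f_j:=1-\chi(1-f_j)$ is also admissible in \eqref{eq:per}, and $\int|\nabla\tilde f_j|\dm\le\int\chi|\nabla f_j|\dm+o(1)$.
\end{itemize}
The \emph{isoperimetric profile} is $I(v):=\inf\{\Per(E)\,;\,\m(E)=v\}$. We denote by $I_*$ its lower semicontinuous envelope on $(0,\m(X))$.

\subsection{The curvature-dimension condition}

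A \emph{geodesic} is a curve $\gamma:[0,1]\to X$ with $d(\gamma_s,\gamma_{s'})=(s'-s)\,d(\gamma_0,\gamma_1)$ for $s\le s'$. A \emph{plan} is a finite measure $\Pi$ on geodesics, and $\mu_s$ denotes its image under $\gamma\mapsto\gamma_s$. In integrals against $\Pi$ we write $x=\gamma_0$, $y=\gamma_1$ and $d=d(x,y)$. Optimality always refers to the cost $d^2$. For a finite measure $\mu=\rho\m+\mu^\perp$ with bounded support we set
\[
S_N(\mu):=N\int\rho^{1-1/N}\dm,\qquad S_\infty(\mu):=-\int\rho\log\rho\dm,
\]
with $S_\infty(\mu):=-\infty$ if the singular part $\mu^\perp$ is not zero. These functionals are weakly upper semicontinuous on measures supported in a fixed compact set~\cite{sturm}.

Let $\sn_a$ solve $f''+af=0$, $f(0)=0$, $f'(0)=1$. Put $\sigma_N^s(\ell):=\sn_{\kappa/N}(s\ell)/\sn_{\kappa/N}(\ell)$, with the value $s$ if $\ell=0$ and $\infty$ if $\kappa\ell^2\ge N\pi^2$. This is non-decreasing in $\ell$ if $\kappa\ge0$, and non-increasing if $\kappa\le0$. For $1<N<\infty$, the space satisfies $\CD^*(\kappa,N)$ if any two probability measures $\mu_i=\rho_i\m$ with bounded supports and densities are joined by an optimal plan such that
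\begin{equation}\label{eq:cdN}
S_{N'}(\mu_s)\ge N'\int\big(\sigma_{N'}^{1-s}(d)\,\rho_0(x)^{-1/N'}+\sigma_{N'}^{s}(d)\,\rho_1(y)^{-1/N'}\big)\,d\nu(x,y)
\end{equation}
for some optimal coupling $\nu$, all $s\in(0,1)$ and all finite $N'\ge N$. The condition $\CD^*(\kappa,\infty)=\CD(\kappa,\infty)$ requires instead
\begin{equation}\label{eq:cdinf}
S_\infty(\mu_s)\ge(1-s)S_\infty(\mu_0)+sS_\infty(\mu_1)+\frac\kappa2\,s(1-s)\int d^2\,d\Pi .
\end{equation}
By scaling, \eqref{eq:cdinf} extends to measures of any equal mass. The condition $\CD(\kappa,N)$ of Lott, Sturm and Villani~\cite{lv,sturm} implies $\CD^*(\kappa,N)$, see \cite{bs}. It also forces the support of $\m$ to be a length space, so our standing assumptions only amount to discarding the complement of that support.

Letting $N'\to\infty$ in \eqref{eq:cdN} gives \eqref{eq:cdinf}. Moreover, if $N<\infty$ then closed bounded sets are compact. Indeed, apply \eqref{eq:cdN} with $\mu_1$ fixed, $\mu_0$ concentrated near a point $z$, and $s$ small. Then $N\m(B(z,r))^{1/N}\ge S_N(\mu_s)\ge c(r)>0$ for all $z$ in a given bounded set, which is therefore totally bounded.

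\subsection{Two lemmas on optimal transport}

The first lemma differentiates the entropy at a density which is allowed to vanish. Compare with \cite[Prop.~5.10]{gigli}. By passing to the reverse space, it also applies at $s=1$.

\begin{lemma}\label{lem:entropy}
Let $1<N\le\infty$, and let $\Pi$ be a plan whose geodesics lie in a bounded set $Y$. If $\mu_0=\rho\m$ and $r:=\rho^{1-1/N}$ is Lipschitz, then
\[
\limsup_{s\to0^+}\frac{S_N(\mu_s)-S_N(\mu_0)}s\le\int\limsup_{s\to0^+}\frac{r(x)-r(\gamma_s)}s\,\frac{d\Pi}{\rho(x)} .
\]
\end{lemma}

\begin{proof}
Let $Q(b):=(N-1)b^{-1/(N-1)}$, or $Q(b):=-1-\log b$ if $N=\infty$. By concavity, the integrand of $S_N$ at a value $a$ of the density is at most $aQ(b)+b$ for every $b>0$, with equality if $b=a^{1-1/N}$. We take $b=r+\delta s$ with $\delta>0$, and get
\[
\frac{S_N(\mu_s)-S_N(\mu_0)}s\le\int\frac{Q(r(\gamma_s)+\delta s)-Q(r(x))}s\,d\Pi+\delta\,\m(Y).
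\]
Since $r(\gamma_s)\ge(r(x)-Cs)_+$, we have $r(\gamma_s)+\delta s\ge c_\delta\,r(x)$ with $c_\delta>0$. As $Q'(r)=-1/\rho$, the integrand is bounded by $C_\delta/\rho(x)$, which is $\Pi$-integrable. We apply Fatou's lemma and then let $\delta\to0$.
\end{proof}

The second lemma produces two measures whose densities are prescribed functions of their own Kantorovich potentials. Part (ii) is a variant of the slope estimates for the Hopf--Lax formula in \cite[Sect.~3]{ags}.

\begin{lemma}\label{lem:potentials}
Let $Y$ be an open ball, and $c:=d^2/(2t)+c_0$ with $t>0$ and $c_0\in\R$. Let $R_0,R_1:Y\times\R\to[0,\infty)$ be continuous and bounded on bounded sets, with $R_0$ non-decreasing and $R_1$ non-increasing in the second variable. Suppose that $a\mapsto\int_Y(R_0-R_1)(\cdot,a)\dm$ takes both signs. Then there are Lipschitz functions $f_0,f_1$ on $Y$ with $f_1(y)-f_0(x)\le c(x,y)$ and the following properties.
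\begin{itemize}
\item[(i)] The densities $\rho_i:=R_i(\cdot,f_i)1_Y$ have the same mass. Every optimal coupling of $\rho_0\m$ and $\rho_1\m$ is concentrated on \emph{contact pairs}, that is, pairs with $f_1(y)-f_0(x)=c(x,y)$.
\item[(ii)] There are equi-Lipschitz functions $f_0^j<f_0$ and $f_1^j>f_1$, converging uniformly to $f_0$ and $f_1$, such that $\limsup_j|\nabla f^j_0|(x)$ and $\limsup_j|\nabla f^j_1|(y)$ are at most $d(x,y)/t$ for each contact pair.
\item[(iii)] If a geodesic $\gamma$ joins a contact pair, then $f_0(\gamma_s)-f_0(x)$ and $f_1(y)-f_1(\gamma_{1-s})$ are at least $(s-s^2/2)\,d(x,y)^2/t$ for small $s>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We minimize
\[
\int_Y\Big(\int_0^{f_0}R_0(\cdot,a)\,da-\int_0^{f_1}R_1(\cdot,a)\,da\Big)\dm
\]
over the convex set of bounded Borel pairs with $f_1(y)-f_0(x)\le c(x,y)$. The value does not increase if we replace $f_0$ by $\sup_y\{f_1(y)-c(\cdot,y)\}$ and then $f_1$ by $\inf_x\{f_0(x)+c(x,\cdot)\}$. The resulting pairs are equi-Lipschitz, with $f_1-f_0$ uniformly bounded. By the sign hypothesis, adding a common constant makes them uniformly bounded without increasing the value. So a minimizing sequence has a pointwise convergent subsequence, whose limit is a minimizer. Applying the two replacements once more, we may assume that they leave it unchanged.

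The first order condition says that $(f_0,f_1)$ maximizes $\int g_1\rho_1\dm-\int g_0\rho_0\dm$ among admissible pairs $(g_0,g_1)$. Adding constants shows that the masses agree, and Kantorovich duality \cite[Thm.~5.10]{villani} gives (i). The constraint at $(\gamma_s,y)$ and at $(x,\gamma_{1-s})$ gives (iii).

For (ii), put $f_0^j(z):=\sup_{y'\in Y}\{f_1(y')-c(z,y')-d(z,y')^2/j\}-1/j$. Let $(x,y)$ be a contact pair. If $y'$ attains this supremum at $z=x$ up to $\delta$, then $d(x,y')^2\le d(x,y)^2+j\delta$. Almost maximizers at points near $x$ are almost maximizers at $x$, so only such $y'$ matter near $x$. As $-d(\cdot,y')$ is $1$-Lipschitz, we obtain $|\nabla f_0^j|(x)\le(1/t+2/j)\,d(x,y)$. The functions $f_1^j$ are defined symmetrically.
\end{proof}

\subsection{Laplacian bounds for distance functions}

If $\m(E)>0$, we set
\[
u(y)=d_E(y):=\inf\{d(x,y)\,;\,x\in\supp(\m|_E)\}.
\]
This function is $1$-Lipschitz and vanishes a.e.\ on $E$. On $\{u>0\}$ we have $|\nabla u|=1$, because $X$ is a length space. For Lipschitz $\zeta$, convexity of the slope allows us to define on this set
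\[
D\zeta:=\lim_{r\to0^+}\frac{|\nabla(u+r\zeta)|-1}r\le|\nabla\zeta| .
\]
Linearizing at a point, we see that
\begin{equation}\label{eq:chain}
D\big(g(u,f)\big)=\partial_1g+\partial_2g\,Df\qquad\text{if $g\in C^1$ and }\partial_2g\ge0 .
\end{equation}
Let $O\subset(0,\infty)$ be an open interval and $H$ a continuous function on $O$. We say that \emph{$\Delta u\le H(u)$ over $O$} if
\[
\int_{\{\zeta>0\}}\big(D\zeta+H(u)\zeta\big)\dm\ge0
\]
for every Lipschitz $\zeta\ge0$ with bounded support such that $u(\supp\zeta)$ is relatively compact in $O$. This is modeled on \cite{gigli}. On Finsler manifolds, and on $\RCD(\kappa,N)$ spaces with $N<\infty$, it is the usual distributional inequality. By \eqref{eq:chain} and a partition of unity on $O$, the condition is local in $O$.

A \emph{test triple} $(g,f,\chi)$ consists of $g\in C^1(\R^2)$ with $g\ge0$ and $\partial_2g\ge0$, a Lipschitz function $f$, and a Lipschitz function $\chi\ge0$ with bounded support. It is \emph{supported in} an interval if $g(s,\cdot)=0$ for $s$ outside a compact subset of that interval.

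\begin{lemma}\label{lem:triples}
We have $\Delta u\le H(u)$ over $O$ if and only if every test triple supported in $O$ satisfies
\begin{equation}\label{eq:triples}
\int\Big\{\chi\big(\partial_1g+\partial_2g\,|\nabla f|+H(u)\,g\big)+g\,|\nabla\chi|\Big\}\dm\ge0,
\end{equation}
where $g$ and its derivatives are evaluated at $(u,f)$.
\end{lemma}

\begin{proof}
For necessity take $\zeta=\chi\,g(u,f)$. The integrand in \eqref{eq:triples} is non-negative where $\zeta=0$, since $\nabla g$ vanishes at the zeros of $g$. Conversely, given $\zeta$, take $f=u+r\zeta$, $\chi=1$ near $\supp\zeta$, and $g(s,s')=\alpha(s)\beta(s'-s)$. Here $\alpha$ is a cutoff equal to $1$ near $u(\supp\zeta)$, and $\beta$ is non-decreasing and vanishes on $(-\infty,0]$. Then \eqref{eq:triples} reads
\[
\int\big\{\beta'(r\zeta)\big(|\nabla(u+r\zeta)|-1\big)+H(u)\beta(r\zeta)\big\}\dm\ge0 .
\]
We let $\beta'$ increase to $1_{(0,\infty)}$, divide by $r$ and let $r\to0$.
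\end{proof}

If $g$ and $\nabla g$ are bounded and $u^{-1}(C)$ has finite measure for compact $C\subset O$, then \eqref{eq:triples} also holds with $\chi=1$. This follows by using cutoffs of large balls.

\section{A diffuse partitioning problem}\label{sec:diffuse}

In this section $X$ satisfies $\CD(\kappa,\infty)$. We fix $T>0$, $\la'\in\R$ and $\kappa'<\kappa$, and put $H(s):=\la'-\kappa's$. For $0<\eps\le T/2$ we define
\[
U(s):=\frac1{1+e^{-s/\eps}},\qquad\omega:=U',\qquad\vartheta:=\frac{\omega'}{2\omega}=\frac{1/2-U}{\eps}.
\]
Note that $\vartheta$ is decreasing and Lipschitz, and that $U(T)=1-U(-T)\ge5/6$. On $[-T,T]$ we consider the double well
\begin{equation}\label{eq:W}
W:=\omega-\omega(T)=\eps^{-1}\big(U-U(-T)\big)\big(U(T)-U\big)\ge0 .
\end{equation}
For Lipschitz $\phi:X\to[-T,T]$ let $\cD^0(\phi):=\frac12\int\omega(\phi)|\nabla\phi|^2\dm$. For Borel $\phi:X\to[-T,T]$, let $\cD(\phi)$ be the infimum of $\liminf_j\cD^0(\phi_j)$ over Lipschitz sequences with $\|\phi_j-\phi\|_1\to0$. The \emph{diffuse perimeter} is
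\[
\cE(\phi):=\cD(\phi)+\frac12\int W(\phi)\dm .
\]
Fubini's theorem and \eqref{eq:W} give
\begin{equation}\label{eq:layer}
\int_{-T}^T\omega(s)\,\m\big(\{\phi\le s\}\triangle\{\phi\le0\}\big)\,ds\le3\eps\int W(\phi)\dm .
\end{equation}

We will use the following \emph{truncation property}. Suppose that $\psi-\delta\le\phi\le\bar\psi+\delta$, where $\psi,\bar\psi$ are $1$-Lipschitz, and let $\delta'>\delta$. Then a sequence $\phi_j$ realizing $\cD(\phi)$ still does so after truncation between $\psi-\delta'$ and $\bar\psi+\delta'$. Indeed, the slope changes only on a set whose measure tends to zero, and there it is at most $\max\{1,|\nabla\phi_j|\}$.

\subsection{Lipschitz solutions of an obstacle problem}

Given $A>0$ and a function $\psi$, we set
\begin{align*}
\Gamma(x,s,\xi)&:=\vartheta(s)(1-\xi^2)+H(s)+A\big(s-\psi(x)\big),\\
\cG(\phi)&:=\cD(\phi)+\int\!\!\int_{\psi(x)}^{\phi(x)}\Gamma(x,s,0)\,\omega(s)\,ds\dm(x)\qquad\text{if }\phi-\psi\in L^1 .
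\end{align*}
We write $\cG^0$ for the same functional with $\cD^0$ in place of $\cD$.

\begin{proposition}\label{prop:obstacle}
There is $A=A(\eps,\kappa,\kappa')>0$ with the following property. Let $\psi\le\bar\psi$ be $1$-Lipschitz functions with values in $[-T,T]$, such that $\cD(\psi)<\infty$ and $B_0:=\{\psi<\bar\psi\}$ is bounded. Then $\cG$ attains its minimum over all Borel functions between $\psi$ and $\bar\psi$ at a $1$-Lipschitz function.
\end{proposition}

\begin{proof}
For $t,M>0$ we write $c:=d^2/(2t)+t/2+M\ge d+M$ and $\xi:=d(x,y)/t$.

\emph{Step 1: choice of $A$.} We claim that, for $A$ large and independent of $t$ and $M$,
\begin{equation}\label{eq:gap}
\Gamma(y,s_1,\xi)-\Gamma(x,s_0,\xi)+\kappa t\xi^2\ge M\qquad\text{whenever }s_1-s_0\ge c(x,y).
\end{equation}
Put $e:=s_1-s_0-t\xi\ge M+t(\xi-1)^2/2$. The terms with $A$ contribute at least $Ae$, since $\psi$ is $1$-Lipschitz. Those with $\vartheta$ contribute at least $-C(e+t\xi)(1-\xi^2)_+$. The remaining terms equal $-\kappa'e+t(\kappa\xi^2-\kappa'\xi)$. So the left side of \eqref{eq:gap} is at least
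\[
(A-C_1)\,e+t\big\{\kappa-\kappa'-C_1|\xi-1|-C_1(\xi-1)^2\big\}\ge(A-C_2)\,e ,
\]
where we used Young's inequality, $\kappa>\kappa'$ and $t(\xi-1)^2\le2e$. The constants depend only on $\eps,\kappa,\kappa'$, and we take $A:=C_2+1$.

\emph{Step 2: two competitors.} Let $\cA_\delta$ be the set of Borel $\phi:X\to[-T,T]$ such that $(\phi-\bar\psi)_++(\psi-\phi)_+$ has supremum and integral at most $\delta$. Fix $t,M>0$, a ball $Y$ containing the unit neighborhood of $B_0$, and a Lipschitz function $\phi\in\cA_\delta$ with $2\delta<M$. Lemma~\ref{lem:potentials} provides $f_0,f_1$ and densities of equal mass, given on $Y$ by
\[
\rho_0=\big(U(f_0)-U(\phi)\big)_+,\qquad\rho_1=\big(U(\phi)-U(f_1)\big)_+ .
\]
Let $\phi^+:=\max\{\phi,f_0\}$ and $\phi^-:=\min\{\phi,f_1\}$ on $Y$, and $\phi^\pm:=\phi$ elsewhere. We will show that $\phi^\pm\in\cA_\delta$ and
\begin{equation}\label{eq:gain}
\cG(\phi^+)+\cG(\phi^-)\le2\cG^0(\phi)-M\int\rho_0\dm .
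\end{equation}

We may assume that the mass is positive. Let $\Pi$ be an optimal plan from $\rho_0\m$ to $\rho_1\m$ satisfying \eqref{eq:cdinf}. For $\Pi$-a.e.\ geodesic we have $\phi(x)<f_0(x)$, $f_1(y)<\phi(y)$ and $f_1(y)-f_0(x)=c(x,y)\ge d+M$. Since the obstacles are $1$-Lipschitz,
\[
\psi(x)-\delta<f_0(x)<\bar\psi(x)-\delta,\qquad\psi(y)+\delta<f_1(y)<\bar\psi(y)+\delta .
\]
In particular $x,y\in B_0$. By continuity the $\rho_i$ vanish outside $\overline{B_0}$, so they are Lipschitz on $X$. The same inequalities give $\phi^\pm\in\cA_\delta$.

We approximate $\phi^+$ on $Y$ by $\max\{\phi,f_0^j\}$. This function equals $\phi$ near each point where $\rho_0=0$. Near a point where $\rho_0>0$, it equals $f_0^j$ for large $j$. By Lemma~\ref{lem:potentials}(ii) and Fatou's lemma,
\begin{equation}\label{eq:Dplus}
\cD(\phi^+)-\cD^0(\phi)\le\frac12\int\big(\omega(f_0)\,\xi^2-\omega(\phi)|\nabla\phi|^2\big)(x)\,\frac{d\Pi}{\rho_0(x)} .
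\end{equation}
The same holds for $\phi^-$, with $f_1,\rho_1,y$ in place of $f_0,\rho_0,x$.

Let $\langle\cdot\rangle_0$ and $\langle\cdot\rangle_1$ be the averages with respect to $\omega(s)\,ds$ over $[\phi(x),f_0(x)]$ and $[f_1(y),\phi(y)]$. These intervals have weights $\rho_0(x)$ and $\rho_1(y)$. Let $\Sigma_0$ and $\Sigma_1$ be the upper right derivatives at $s=0$ of $S_\infty(\mu_s)$ and $S_\infty(\mu_{1-s})$. We use Lemmas~\ref{lem:entropy} and~\ref{lem:potentials}(iii), and then $2\xi|\nabla\phi|\le\xi^2+|\nabla\phi|^2$ and \eqref{eq:Dplus}, to get
\begin{align*}
\frac{\Sigma_0}t&\le\int\big(\omega(\phi)\,\xi\,|\nabla\phi|-\omega(f_0)\,\xi^2\big)(x)\,\frac{d\Pi}{\rho_0(x)}
\le\cD^0(\phi)-\cD(\phi^+)-\int\xi^2\langle\vartheta\rangle_0\,d\Pi\\
&=\cG^0(\phi)-\cG(\phi^+)+\int\langle\Gamma(x,\cdot,\xi)\rangle_0\,d\Pi .
\end{align*}
At the other endpoint the same computation gives
\[
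\frac{\Sigma_1}t\le\cD^0(\phi)-\cD(\phi^-)+\int\xi^2\langle\vartheta\rangle_1\,d\Pi
=\cG^0(\phi)-\cG(\phi^-)-\int\langle\Gamma(y,\cdot,\xi)\rangle_1\,d\Pi .
\]
By \eqref{eq:cdinf} we have $\Sigma_0+\Sigma_1\ge\kappa t^2\int\xi^2\,d\Pi$. Inequality \eqref{eq:gap} applies to all $s_0\le f_0(x)$ and $s_1\ge f_1(y)$. Adding the two estimates therefore yields \eqref{eq:gain}.

\emph{Step 3: conclusion.} As $\delta\to0$, the finite numbers $\inf_{\cA_\delta}\cG$ increase to a limit $m_0\le\inf_{\cA_0}\cG$. By the truncation property there are $\delta_k\to0$ and Lipschitz functions $\phi_k\in\cA_{\delta_k}$ with $\cG^0(\phi_k)\to m_0$. For fixed $t,M,Y$, the masses associated to $\phi_k$ in Step 2 tend to zero by \eqref{eq:gain}. Since $\omega(T)\,(\phi_k(y)-\phi_k(x)-c(x,y))_+\le\rho_0(x)+\rho_1(y)$, we obtain
\begin{equation}\label{eq:almostlip}
\int_Y\int_Y\big(\phi_k(y)-\phi_k(x)-c(x,y)\big)_+\dm(x)\dm(y)\to0 .
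\end{equation}
Pass to a subsequence with a weak$^*$ limit $\phi$ in $L^\infty$. The infimum of $c$ over rational $t,M>0$ is $d$, so $\phi(y)-\phi(x)\le d(x,y)$ for a.e.\ pair. Averaging over small balls gives a $1$-Lipschitz representative of $\phi$, which lies between $\psi$ and $\bar\psi$.

If $B$ is a Borel set of diameter at most $r$, then \eqref{eq:almostlip} with $t=M=r$ and the convergence of the averages over $B$ give $\limsup_k\int_B|\phi_k-\phi|\dm\le3r\,\m(B)$. We partition $B_0$ into countably many such sets and let $r\to0$. Outside $B_0$ we use that $\phi_k\in\cA_{\delta_k}$. It follows that $\|\phi_k-\phi\|_1\to0$, and hence $\cG(\phi)\le m_0$.
\end{proof}

\subsection{Approximation of one-sided minimizers}

Let $E$ be a Borel set with $\Per(E)<\infty$, such that $\m(E)$ and $\m(X\setminus E)$ are positive and not both infinite. We call $E$ a \emph{$\la$-subminimizer}, where $\la\in\R$, if there is $\eta>0$ such that
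\begin{equation}\label{eq:submin}
\Per(E)\le\Per(F)+\la\,\m(E\setminus F)\qquad\text{for all }F\subset E\text{ with }\m(E\setminus F)\le2\eta .
\end{equation}
In this subsection $E$ is such a set, $u:=d_E$ and $\la'>\la$. When a sequence $\eps_k$ is given, $U,\omega,\vartheta,W,\cD,\cE$ are taken with $\eps=\eps_k$. The next construction is close to the one in \cite{adg}.

\begin{lemma}\label{lem:recovery}
There are $\eps_k\to0$ and $1$-Lipschitz functions $\phi_k:X\to[-T,T]$ with $\limsup_k\cE(\phi_k)\le\Per(E)$ and $\m(\{\phi_k\le0\}\triangle E)\to0$. Moreover, for each bounded set $B$ and all large $k$, we have $\phi_k\ge\min\{T,u-1/k\}$ on $B\cap\{u>1/k\}$.
\end{lemma}

\begin{proof}
Fix $k\ge3$. By (P4) and a further cutoff on a large ball, there is a Lipschitz function $f:X\to[0,1]$ which is constant, equal to $0$ or $1$, outside a bounded set, and satisfies
\[
f=1\text{ on }B(o,k)\cap\{u\ge1/k\},\qquad\|f-1_{X\setminus E}\|_1\le k^{-2},\qquad\int|\nabla f|\dm\le\Per(E)+\frac1k .
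\]
For $l\in(0,1)$ let $A_l:=\{f\le l\}$ and $b_l(x):=d(A_l,x)-d(x,X\setminus A_l)$. The truncation $\phi^l$ of $b_l$ at $\pm T$ is $1$-Lipschitz, because $X$ is a length space. The sets $\{|b_l|\le T\}$ lie in a fixed bounded set $Y$, so $\cE(\phi^l)\le\int_Y\omega(b_l)\dm$.

If $|b_l(x)|<r$, then $\inf_{d(y,x)<r}f(y)\le l\le\sup_{d(x,y)<r}f(y)$. The set of such $l$ has length at most $Cr$, and at most $2r(|\nabla f|(x)+o(1))$ as $r\to0$. The function $\omega$ is an average of the functions $(2r)^{-1}1_{(-r,r)}$, with respect to a probability which concentrates at $r=0$ as $\eps\to0$. Hence
\[
\limsup_{\eps\to0}\int_0^1\!\!\int_Y\omega(b_l)\dm\,dl\le\int|\nabla f|\dm .
\]
So there are $\eps_k<\min\{1/k,T/2\}$ and $l\in(1/k,1-1/k)$ with $(1-2/k)\,\cE(\phi^l)\le\Per(E)+2/k$. We take $\phi_k:=\phi^l$. Then $\{\phi_k\le0\}=A_l$ and $\m(A_l\triangle E)\le1/k$. The last assertion holds because $A_l\cap B(o,k)\subset\{u<1/k\}$.
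\end{proof}

\begin{proposition}\label{prop:approx}
There are $\eps_k\to0$ and $1$-Lipschitz functions $\psi_k:X\to[-T,T]$ such that:
\begin{itemize}
\item[(i)] $(\psi_k)_+\to\min\{u,T\}$ pointwise, and $\psi_k/\eps_k\to\infty$ a.e.\ on $X\setminus E$. On any bounded set where $\inf u>0$, we have $\psi_k\ge0$ for large $k$.
\item[(ii)] $\int W(\psi_k)Z(\psi_k)\dm\to Z(0)\Per(E)$ for every Lipschitz function $Z$ on $[-T,T]$.
\item[(iii)] For every test triple supported in $(-\infty,T)$, with $g$ evaluated at $(\psi_k,f)$,
\begin{equation}\label{eq:EL}
\int\Big\{\chi\big(\max\{\vartheta(\psi_k)\,g,\partial_1g\}+\partial_2g\,|\nabla f|+H(\psi_k)\,g\big)+g\,|\nabla\chi|\Big\}\dm\ge0 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
We take $\eps_k,\phi_k$ from Lemma~\ref{lem:recovery}, and pass to subsequences without notice. For $\phi\ge\phi_k$ set
\[
V_k(\phi):=\int\!\!\int_{\phi_k}^{\phi}\omega\,ds\dm,\qquad\cF_k(\phi):=\cE(\phi)+\int\!\!\int_{\phi_k}^{\phi}H\omega\,ds\dm .
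\]
Let $\mathcal S_k$ be the set of $1$-Lipschitz functions $\phi$ with $\phi_k\le\phi\le T$, $V_k(\phi)\le\eta$ and $\cF_k(\phi)\le\cF_k(\phi_k)$. It contains $\phi_k$. Since $\omega\ge\omega(T)>0$ on $[-T,T]$, monotone convergence and lower semicontinuity show that it is closed under increasing limits. So it has a maximal element $\psi_k$: take the limit of an increasing sequence whose $j$-th term maximizes $V_k$, up to $1/j$, among the elements above the previous term.

\emph{Step 1: $\psi_k$ stays close to $E$.} The energies $\cE(\psi_k)\le\cE(\phi_k)+\eta\max_{[-T,T]}|H|$ are bounded. We may assume that $V_k(\psi_k)\to v\in[0,\eta]$. Applying Fubini's theorem and \eqref{eq:layer} to $\phi_k$ and $\psi_k$, we find
\[
\m(\{\phi_k\le0<\psi_k\})\to v,\qquad\int\!\!\int_{\phi_k}^{\psi_k}H\omega\,ds\dm\to\la'v .
\]
Fix $r\in\R$ and let $F_k:=\{\psi_k\le\eps_kr\}$. Since $W\ge c_r/\eps_k$ between $0$ and $\eps_kr$, we have $\m(F_k\triangle\{\psi_k\le0\})\to0$. Thus $\m(F_k\setminus E)\to0$ and $\m(E\setminus F_k)\to v$. By (P2), (P1) and \eqref{eq:submin},
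\[
\liminf_k\Per(F_k)\ge\liminf_k\big\{\Per(F_k\cap E)+\Per(F_k\cup E)-\Per(E)\big\}\ge\Per(E)-\la v .
\]
Put $\beta(s):=1-|s|/T$, $a_k:=2\cD(\psi_k)$, $b_k:=\int W(\psi_k)\dm$ and $b_k':=\int(W\beta^2)(\psi_k)\dm$. Applying (P3), the Cauchy--Schwarz inequality and $W\le\omega$ to a sequence realizing $\cD(\psi_k)$, and then (P1), we get
\[
\int_{-T}^T(W\beta)(s)\,\Per(\{\psi_k\le s\})\,ds\le\sqrt{a_kb_k'} .
\]
Fatou's lemma in the variable $r=s/\eps_k$ now gives
\[
\Per(E)-\la v\le\liminf_k\sqrt{a_kb'_k}\le\limsup_k\frac{a_k+b_k}2\le\Per(E)-\la'v .
\]
As $\la'>\la$, we conclude that $v=0$ and that $a_k,b_k,b'_k$ all tend to $\Per(E)$. In particular $\int W(\psi_k)|\psi_k|\dm\to0$, which proves (ii).

Since $\m(F_k\triangle E)\to0$ for every $r$, a subsequence satisfies $\psi_k/\eps_k\to\infty$ a.e.\ on $X\setminus E$. Also, each ball centered on $\supp(\m|_E)$ meets $\{\psi_k\le0\}$ for large $k$, so $\limsup_k\psi_k\le u$. The rest of (i) follows from $\psi_k\ge\phi_k$.

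\emph{Step 2: $\psi_k$ solves an obstacle problem.} Fix $k$ so large that $\psi:=\psi_k$ has $V_k(\psi)<\eta$, and fix a test triple as in (iii). Define the $1$-Lipschitz function
\[
\bar\psi:=\min\big\{T,\ \psi+\delta,\ \max\{\psi,R-d(\cdot,o)\}\big\}.
\]
We choose $R$ so large that $\bar\psi=\min\{T,\psi+\delta\}$ on $\supp\chi$, and then $\delta>0$ so small that $V_k(\bar\psi)\le\eta$. Let $\phi$ be the $1$-Lipschitz minimizer in Proposition~\ref{prop:obstacle}. Since $W'/2=\vartheta\omega$, we have $\cF_k(\phi)-\cF_k(\psi)\le\cG(\phi)-\cG(\psi)\le0$. Thus $\phi\in\mathcal S_k$, and $\phi=\psi$ by maximality. So $\psi$ minimizes $\cG$ among all Borel functions between $\psi$ and $\bar\psi$.

\emph{Step 3: first variation.} By the truncation property, $\cD(\psi)$ is realized by a sequence $\psi^j$ which converges uniformly to $\psi$. Let $G_j:=|\nabla\psi^j|$, and let $b:X\to[0,1]$ be Lipschitz with bounded support. The functions $(1-b)\psi^j+b\psi$ also approximate $\psi$. Their squared slopes are at most $(1-b)G_j^2+b$, up to an error tending to $0$ in $L^1$. Therefore $\limsup_j\int b\,\omega(\psi)(G_j^2-1)\dm\le0$. It follows that
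\begin{equation}\label{eq:Gj}
\limsup_j\int b\,G_j^2\dm\le\int b\dm
\end{equation}
for every bounded, uniformly continuous $b\ge0$ with bounded support. In particular, any weak $L^2$ limit of the $G_j$ is at most $1$.

For small $r>0$, the function $\phi^r:=\psi+r\chi\,g(\psi,f)/\omega(\psi)$ lies between $\psi$ and $\bar\psi$. Define $\phi^{r,j}$ by the same formula with $\psi^j$ in place of $\psi$. The chain rule and $\omega'=2\vartheta\omega$ give, with coefficients evaluated at $(\psi^j,f)$ and $C$ independent of $j$,
\[
\cD^0(\phi^{r,j})\le\cD^0(\psi^j)+r\int\Big\{\chi(\partial_1g-\vartheta g)\,G_j^2+\big(\chi\,\partial_2g\,|\nabla f|+g|\nabla\chi|\big)G_j\Big\}\dm+Cr^2 .
\]
We let $j\to\infty$, use \eqref{eq:Gj}, and add the variation of the second term of $\cG$. The result is
\[
0\le\frac{\cG(\phi^r)-\cG(\psi)}r\le\int\Big\{\chi\big((\partial_1g-\vartheta g)_++\partial_2g\,|\nabla f|+(\vartheta+H)g\big)+g|\nabla\chi|\Big\}\dm+Cr .
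\]
Letting $r\to0$ proves (iii).
\end{proof}

\section{Laplacian comparison and consequences}\label{sec:laplace}

We first let $\eps_k\to0$ in \eqref{eq:EL}. This gives a comparison which does not involve the dimension.

\begin{proposition}\label{prop:adim}
Let $E$ be a $\la$-subminimizer in a $\CD(\kappa,\infty)$ space, and $u:=d_E$. Then $\Delta u\le\la-\kappa u$ over $(0,\infty)$. Moreover, the image of $\m|_{X\setminus E}$ under $u$ has a density $p$ on $[0,\infty)$, and $p(s)\le\Per(E)\,e^{\la s-\kappa s^2/2}$.
\end{proposition}

\begin{proof}
Fix $T>0$, $\la'>\la$ and $\kappa'<\kappa$, and take $\psi_k$ from Proposition~\ref{prop:approx}. Consider a test triple supported in $(0,T)$. Wherever $g\ne0$ we have $\vartheta(\psi_k)\le-c/\eps_k$ for a fixed $c>0$, while $\partial_1g=0$ wherever $g=0$. Hence $\max\{\vartheta g,\partial_1g\}$, evaluated at $(\psi_k,f)$, is bounded on $\supp\chi$ and converges pointwise to $\partial_1g(u,f)$. So \eqref{eq:EL} becomes \eqref{eq:triples} in the limit, and $\Delta u\le H(u)$ over $(0,T)$.

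Next, let $h(s):=\exp\int_0^sH$, and let $\varphi\ge0$ be a continuous function with compact support in $(-T,T)$. On $[-T,T]$ we put
\[
Z(s):=\frac1{h(s)}\int_s^T\varphi h,\qquad\widetilde U(s):=\int_{-T}^sW,\qquad g:=\widetilde UZ,
\]
and we extend $g$ by zero. Then $Z'+HZ=-\varphi$. From $\widetilde U\le U-U(-T)$ and \eqref{eq:W} we get $W\ge(\vartheta+\frac1{3\eps})\widetilde U$. For small $\eps$ it follows that
\[
\max\{\vartheta g,g'\}+Hg\le WZ-\widetilde U\min\{\varphi,Z/(4\eps)\}.
\]
The function $g(\psi_k)\le C_kW(\psi_k)$ is integrable. So we may let $\chi$ increase to $1$ in \eqref{eq:EL}, and obtain
\[
\int\big(\widetilde U\min\{\varphi,Z/(4\eps_k)\}\big)(\psi_k)\dm\le\int(WZ)(\psi_k)\dm .
\]
Note that $Z>0$ wherever $\varphi>0$, and that $\widetilde U(\psi_k)\to1$ a.e.\ on $X\setminus E$. Fatou's lemma and Proposition~\ref{prop:approx}(i),(ii) yield
\[
\int_{X\setminus E}\varphi(u)\dm\le\Per(E)\int_0^T\varphi h\,ds .
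\]
Finally we let $\la'\to\la$, $\kappa'\to\kappa$ and $T\to\infty$.
\end{proof}

To recover the dimensional term we transport a Laplacian bound from one level of $u$ to a nearby level.

\begin{lemma}\label{lem:step}
Let $X$ satisfy $\CD^*(\kappa,N)$ with $1<N<\infty$, and let $u=d_E$. For each $h_0>0$ there are $\ell_0,C>0$, depending only on $h_0,\kappa,N$, with the following property. If $a>0$, $|h|\le h_0$, $0<\ell\le\ell_0$, and $\Delta u\le h$ over an interval containing $a$, then
\[
\Delta u\le h-\ell\Big(\kappa+\frac{h^2}{N-1}\Big)+C\ell^2
\]
over an interval containing $a+\ell$.
\end{lemma}

\begin{proof}
Put $\theta:=h/(N-1)$ and take $\ell_0$ small. Let $O$ be a small interval around $a$ over which $\Delta u\le h$. Let $q\in C^1(\R)$ satisfy $q'(s)=\ell+\theta\ell(s-a)$ on $O$, with $q'$ constant on each side of $O$. We shrink $O$ so that $|q'-\ell|\le\ell^3$. For $\tau$ in a small interval $O'$ around $a+\ell$, the function $s\mapsto q(s)+(\tau-s)_+^2/2$ decreases and then increases. Its only minimum point is $\tau-L(\tau)\in O$, where
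\[
L(\tau):=\ell+\frac{\theta\ell}{1+\theta\ell}\,(\tau-a-\ell)=q'\big(\tau-L(\tau)\big).
\]
Let $\zeta\ge0$ be a non-zero Lipschitz function with compact support in $u^{-1}(O')$. Put $r_1:=\zeta/L(u)$ and $\rho_1:=r_1^{N/(N-1)}$. After scaling $\zeta$, we may assume that $\mu_1:=\rho_1\m$ is a probability measure.

\emph{Step 1: transport almost along the rays of $u$.} Let $Y$ be a ball containing a large neighborhood of $\supp\zeta$. For $k\in\mathbb N$ we apply Lemma~\ref{lem:potentials} with $c=d^2/2$, $R_1=\rho_1$ and $R_0(\cdot,s)=(k(s-q(u))_+)^{N/(N-1)}$. We obtain potentials $f_0,f_1$ and a probability density
\[
\rho_0=(kw)^{N/(N-1)},\qquad w:=(f_0-q(u))_+\,1_Y ,
\]
all depending on $k$. The functions $w$ are equi-Lipschitz on the relatively compact open set $Y$ and tend to $0$ in $L^1$. Hence $\sup w\to0$.

Let $(x,y)$ be a contact pair with $w(x)>0$ and $y\in\supp\zeta$. On a shortest geodesic from $\supp(\m|_E)$ to $y$, take the point $x'$ with $d(x',y)=L(u(y))$. Then
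\[
q(u(x))+\tfrac12d(x,y)^2\le f_1(y)\le f_0(x')+\tfrac12d(x',y)^2\le\min_s\big\{q(s)+\tfrac12(u(y)-s)_+^2\big\}+\sup w .
\]
Since $d(x,y)\ge(u(y)-u(x))_+$, it follows that, uniformly on such pairs as $k\to\infty$,
\begin{equation}\label{eq:rays}
u(y)-u(x)=L(u(y))+o(1),\qquad d(x,y)=L(u(y))+o(1).
\end{equation}
For large $k$, therefore, $w$ has compact support in $Y\cap u^{-1}(O)$, and $|d-\ell|\le2\ell^3$ for every optimal coupling. Let $\Pi^k$ be a plan as in \eqref{eq:cdN}. Choosing $\ell'=\ell\pm2\ell^3$ according to the sign of $\kappa$, we have
\begin{equation}\label{eq:cdconst}
S_N(\mu_s^k)\ge\sigma_N^{1-s}(\ell')\,S_N(\mu_0^k)+\sigma_N^s(\ell')\,S_N(\mu_1).
\end{equation}
The derivatives of $\sigma^s_N(\ell')$ at $s=1$ and at $s=0$ are, respectively,
\[
\alpha=1-\frac{\kappa\ell^2}{3N}+O(\ell^4),\qquad\beta=1+\frac{\kappa\ell^2}{6N}+O(\ell^4).
\]

\emph{Step 2: the endpoint $s=0$.} We test $\Delta u\le h$ with $q'(u)(f_0^j-q(u))_+1_Y$ and let $j\to\infty$. By \eqref{eq:chain} and Lemma~\ref{lem:potentials}(ii),
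\[
\int q'\,(q'-d)\,\frac{d\Pi^k}{\rho_0(x)}\le\int(q''+hq')\,w\dm=\big(N\theta\ell+O(\ell^3)\big)\int w\dm ,
\]
where $q',q''$ are evaluated at $u(x)$. By Lemma~\ref{lem:potentials}(iii),
\[
\limsup_{s\to0^+}\frac{w(x)-w(\gamma_s)}s\le q'd-d^2\le q'(q'-d).
\]
Since $S_N(\mu_0^k)=Nk\int w\dm$, Lemma~\ref{lem:entropy} and \eqref{eq:cdconst} give
\[
\beta S_N(\mu_1)-\alpha S_N(\mu^k_0)\le(\theta\ell+C_1\ell^3)\,S_N(\mu_0^k).
\]
Thus $S_N(\mu_0^k)\ge\Lambda S_N(\mu_1)$, where $\Lambda:=\beta/(\alpha+\theta\ell+C_1\ell^3)$.

\emph{Step 3: the endpoint $s=1$.} All the geodesics involved lie in a compact set, so a subsequence of $\Pi^k$ converges weakly to a plan $\Pi$ ending at $\mu_1$. By \eqref{eq:cdconst} and upper semicontinuity,
\[
S_N(\mu_{1-s})\ge\big(\Lambda\,\sigma^s_N(\ell')+\sigma_N^{1-s}(\ell')\big)S_N(\mu_1).
\]
By \eqref{eq:rays}, $\Pi$-a.e.\ geodesic has length $L=L(u(y))$ and satisfies $u(\gamma_{1-s})=u(y)-sL$. The definition of $D$ then gives $\limsup_{s\to0^+}(r_1(y)-r_1(\gamma_{1-s}))/s\le L\,Dr_1(y)$. By \eqref{eq:chain}, $L\,Dr_1=D\zeta-L'r_1$. So Lemma~\ref{lem:entropy} at $s=1$ yields
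\[
\int_{\{\zeta>0\}}D\zeta\dm\ge\Big(\frac{\theta\ell}{1+\theta\ell}+N(\Lambda\beta-\alpha)\Big)\int\frac{\zeta}{L(u)}\dm .
\]
The factor in parentheses equals
\[
-(N-1)\theta\ell+\big(\kappa+(N-1)\theta^2\big)\ell^2+O(\ell^3),
\]
and $L=\ell+O(\ell^3)$. This proves the lemma.
\end{proof}

The model Jacobian is $\cJ_\la(s):=e^{\la s-\kappa s^2/2}$ if $N=\infty$. If $N<\infty$, it is
\[
\cJ_\la(s):=\Big(\sn'_{\kappa/(N-1)}(s)+\frac{\la}{N-1}\sn_{\kappa/(N-1)}(s)\Big)^{N-1}
\]
on the largest interval around $0$ where the base is positive, and $0$ elsewhere. Let $R_\la\in(0,\infty]$ be its first positive zero. Note that $\cJ_\la(-s)=\cJ_{-\la}(s)$, that $\cJ_\la(s)$ is non-decreasing in $\la$ for $s>0$, and that $H_\la:=\cJ'_\la/\cJ_\la$ solves
\begin{equation}\label{eq:riccati}
H_\la'=-\kappa-\frac{H_\la^2}{N-1},\qquad H_\la(0)=\la .
\end{equation}

\begin{theorem}\label{th:HK}
Let $E$ be a $\la$-subminimizer in a $\CD^*(\kappa,N)$ space, $1<N\le\infty$, and let $u:=d_E$. Then $\Delta u\le H_\la(u)$ over $(0,R_\la)$. The image of $\m|_{X\setminus E}$ under $u$ has a density $p$ such that $p/\cJ_\la$ is non-increasing on $(0,R_\la)$, and
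\begin{equation}\label{eq:HK}
\Per(\{u\le s\})\le p(s)\le\Per(E)\,\cJ_\la(s)\qquad\text{for every }s>0 .
\end{equation}
\end{theorem}

\begin{proof}
For $N=\infty$ the Laplacian bound is in Proposition~\ref{prop:adim}. Let $N<\infty$ and $0<a<b<R_\la$. By that proposition, $\Delta u\le\la+2|\kappa|a$ over an interval containing $a$. We apply Lemma~\ref{lem:step} $j$ times with $\ell=(b-a)/j$. The successive bounds form an Euler scheme for \eqref{eq:riccati}, with an error $O(\ell^2)$ at each step. Taking $a$ small and $j$ large, we find for each $\delta>0$ an interval around $b$ over which $\Delta u\le H_\la(u)+\delta$. The Laplacian bound follows by locality, letting $\delta\to0$.

Now use \eqref{eq:triples} with $\chi=1$ and $g$ depending only on its first variable. It gives $p'\le H_\la p$ on $(0,R_\la)$ and $p'\le(\la-\kappa s)p$ on $(0,\infty)$, in the sense of distributions. We choose $p$ right-continuous. The first inequality and $p(0^+)\le\Per(E)$ give the upper bound in \eqref{eq:HK} on $(0,R_\la)$. If $R_\la<\infty$, then $p(s)\to0$ as $s\uparrow R_\la$, and the second inequality gives $p=0$ on $[R_\la,\infty)$. The lower bound in \eqref{eq:HK} is (P3).
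\end{proof}

\section{Main results}\label{sec:main}

Throughout this section $X$ satisfies $\CD^*(\kappa,N)$, with $\kappa\in\R$ and $1<N\le\infty$. So does the reverse space. In place of the existence of minimizers we use Ekeland's principle~\cite{ekeland}: if $\Psi\ge0$ is lower semicontinuous on a complete metric space, $\Psi(z_0)<\infty$ and $\delta>0$, then there is $z$ with $\Psi(z)+\delta\operatorname{dist}(z,z_0)\le\Psi(z_0)$ which minimizes $\Psi+\delta\operatorname{dist}(z,\cdot)$.

We say that $E$ is \emph{$(\la,\delta)$-critical} if $\m(E)<\infty$, $E$ is a $(\la+\delta)$-subminimizer, and $X\setminus E$ is a $(-\la+\delta)$-subminimizer in the reverse space. Theorem~\ref{th:HK} then applies on both sides of $E$. Let $V(s)$ be the volume of $\{d_E\le s\}$ for $s\ge0$, and of $\{d_{X\setminus E}>-s\}$ for $s\le0$, where the last distance is taken in the reverse space. Then $V$ is locally Lipschitz and non-decreasing, with $V(0)=\m(E)$, $V(-\infty)=0$ and $V(\infty)=\m(X)$. Moreover, $V'$ has a representative $p$ such that
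\begin{equation}\label{eq:twosided}
I(V(s))\le p(s)\le\Per(E)\,\cJ_{\la\pm\delta}(s)\qquad\text{for }\pm s\ge0 .
\end{equation}
A function $\Phi$ \emph{touches $I_*$ from below} at $v_0$ if $\Phi\le I_*$ near $v_0$, with equality at $v_0$. A continuous function touching $I$ from below also touches $I_*$.

\begin{lemma}\label{lem:ekeland}
Let $\Phi\in C^2$ touch $I_*$ from below at $v_0\in(0,\m(X))$, and $\la:=\Phi'(v_0)$. Then there are $(\la,\delta_k)$-critical sets $E_k$ with $0<\delta_k\to0$, $\m(E_k)\to v_0$ and $\Per(E_k)\to\Phi(v_0)$.
\end{lemma}

\begin{proof}
For small $\eta$, the functional $\Psi(F):=\Per(F)-\Phi(\m(F))$ is non-negative on the sets with $|\m(F)-v_0|\le\eta$. These form a complete space for the distance $\m(F\triangle F')$. Choose $F_k$ with $\m(F_k)\to v_0$ and $\Psi(F_k)\le k^{-2}$. Ekeland's principle with $\delta=1/k$ gives $E_k$ with $\m(E_k\triangle F_k)\le1/k$, $\Psi(E_k)\le k^{-2}$, and
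\[
\Per(E_k)\le\Per(F)+\Phi(\m(E_k))-\Phi(\m(F))+\m(E_k\triangle F)/k
\]
for all $F$ close to $E_k$. We apply this to $F\subset E_k$ and to $F\supset E_k$, and use the continuity of $\Phi'$.
\end{proof}

\begin{theorem}\label{th:main}
Let $X$ be any $\CD^*(\kappa,N)$ space, with $\kappa\in\R$ and $1<N\le\infty$.
\begin{itemize}
\item[(i)] If $\Phi\in C^2$ touches $I$ or $I_*$ from below at $v_0\in(0,\m(X))$, then
\[
-\Phi(v_0)\,\Phi''(v_0)\ge\kappa+\frac{\Phi'(v_0)^2}{N-1}.
\]
\item[(ii)] $I$ is finite on $(0,\m(X))$. On the open set $\{I_*>0\}$ it equals $I_*$ and is locally semiconcave. If $\m(X)<\infty$, this set is the whole interval.
\item[(iii)] $I$ is continuous on $(0,\m(X))$ if $N<\infty$, or $\kappa\ge0$, or $\m(X)<\infty$.
\item[(iv)] If $\kappa\ge0$, then $I^{N/(N-1)}$ is concave. For $N=\infty$ this means that $I$ is concave.
\end{itemize}
\end{theorem}

\begin{proof}
Given a function $\Phi$ touching $I_*$ from below at $v_0$, we take $\la$ and $E_k$ from Lemma~\ref{lem:ekeland}. We denote by $V_k$ and $p_k$ the associated functions in \eqref{eq:twosided}.

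(i) Suppose first that $P_0:=\Phi(v_0)>0$. On a fixed small interval $[0,s_0]$ we have $\Phi(V_k)\le V_k'\le\Per(E_k)\cJ_{\la+\delta_k}$ a.e., for large $k$. A subsequence converges uniformly to a Lipschitz function $V$ with $V(0)=v_0$ and
\[
\Phi(V)\le V'\le P_0\,\cJ_\la\qquad\text{a.e.\ on }[0,s_0].
\]
Both bounds equal $P_0+O(s)$, so $V=v_0+P_0s+O(s^2)$. Then both bounds equal $P_0(1+\la s)+O(s^2)$, so $V=v_0+P_0(s+\la s^2/2)+O(s^3)$. Comparing the terms of order $s^2$ in $\Phi(V)\le P_0\cJ_\la$, and using \eqref{eq:riccati}, we obtain
\[
\la^2P_0+\Phi''(v_0)P_0^2\le P_0\,\cJ''_\la(0)=P_0\Big(\la^2-\kappa-\frac{\la^2}{N-1}\Big),
\]
as desired. Suppose now that $P_0=0$ and $\kappa+\la^2/(N-1)>0$. Then $\cJ_{-|\la|+\delta}$ is integrable on $(0,\infty)$ for small $\delta>0$. By \eqref{eq:twosided}, either $\m(E_k)$ or $\m(X\setminus E_k)$ is at most $C\Per(E_k)\to0$. This contradicts $0<v_0<\m(X)$.

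(ii) By (P3), almost all small balls about $o$ have finite perimeter, so $I_*(v_1)<\infty$ for some $v_1$. Minimizing $I_*(v)+C(v-v_1)^2$ with $C$ large produces points near $v_1$ where $I_*$ is touched from below. So a critical set exists, and \eqref{eq:twosided} shows that $I$ is locally bounded on $(0,\m(X))$. In particular, the touching points are dense.

On a compact subinterval of $\{I_*>0\}$ we have $I_*\ge c>0$, and (i) gives $\Phi''\le|\kappa|/c$ at every touching point. A finite lower semicontinuous function is concave if no function with positive second derivative touches it from below. Thus $I_*(v)-|\kappa|v^2/(2c)$ is concave on that subinterval.

Fix $v$ with $I_*(v)>0$. Near $v$, the function $I_*$ is at least $c>0$ and has a Lipschitz constant $L$. Take a touching point $v_0<v$ close to $v$, so that $|\la|\le L$. For large $k$ we have $V_k'\ge c$ until $V_k$ reaches $v$, which therefore happens before the time $s_1:=2(v-v_0)/c$. By \eqref{eq:twosided}, $I(v)\le I_*(v_0)\max_{[0,s_1]}\cJ_{L+1}$. Letting $v_0\to v$ gives $I(v)=I_*(v)$.

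Suppose that $\m(X)<\infty$ and $I_*(v_0)=0$. We take $\Phi=0$ and a ball $B$ with $\m(B)>\max\{v_0,\m(X)-v_0\}$. For large $k$ we have $\m(E_k\cap B)>0$. Hence $\m(B)\le V_k(\operatorname{diam}B)\le\m(E_k)+C\Per(E_k)\to v_0$, a contradiction.

(iii) By (ii), it remains to consider a zero $v_0$ of $I_*$ when $N<\infty$ or $\kappa\ge0$. We replace $\kappa$ by $\min\{\kappa,0\}$, and set $C_0:=\sqrt{-\kappa(N-1)}$, with $C_0:=0$ if $\kappa=0$. By \eqref{eq:riccati}, $H_\delta\le\max\{\delta,C_0\}$ on $(0,\infty)$ for $\delta>0$. We take $\Phi=0$ and integrate the inequality $p'\le H_{\delta_k}p$ of Theorem~\ref{th:HK} on each side of $E_k$. This gives
\[
I(V_k(s))\le p_k(s)\le\Per(E_k)+\max\{\delta_k,C_0\}\,|V_k(s)-\m(E_k)| .
\]
Each $V_k$ takes every value in $(0,\m(X))$. So $I(v)\le C_0|v-v_0|$ for all $v$, and $I$ is continuous at $v_0$.

(iv) If $I_*$ has a zero, the last estimate gives $I\equiv0$. Otherwise $I$ is positive and continuous. If $\Psi$ touches $I^{N/(N-1)}$ from below, then $\Phi:=\Psi^{(N-1)/N}$ touches $I$. At the touching point $\Psi''$ has the sign of $\Phi\Phi''+(\Phi')^2/(N-1)$, which is non-positive by (i). Hence $I^{N/(N-1)}$ is concave.
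\end{proof}

We now return to the anisotropic problem. Let $K\subset\R^{n+1}$, $n\ge1$, be a convex body with $0$ in its interior and support function $h_K$. Let $w$ be a positive function on an open convex set $\Omega$. We measure the volume and the perimeter of $E\subset\Omega$ by $\int_Ew\,dx$ and $\int_{\partial^*E\cap\Omega}h_K(\nu_E)\,w\,d\mathcal H^n$, where $\nu_E$ is the outer unit normal. Let $I_{\Omega,K,w}$ be the resulting profile. For bounded $\Omega$ and $w=1$, the next statement is \cite[Thm.~5.3]{rosales}.

\begin{corollary}\label{cor:convex}
Let $\Omega\subseteq\R^{n+1}$ be any convex domain and $n+1\le N\le\infty$. Suppose that $w^{1/(N-n-1)}$ is concave, where this means that $w$ is constant if $N=n+1$ and that $\log w$ is concave if $N=\infty$. Then $(I_{\Omega,K,w})^{N/(N-1)}$ is concave.
\end{corollary}

\begin{proof}
Take $X=\overline\Omega$, $d(x,y):=\inf\{t>0\,;\,y-x\in tK\}$ and $\m=w\,dx$. If $\partial K$ is smooth with positive curvature, optimal transport is given by a map, it moves along segments, and the $(n+1)$-th root of its Jacobian is concave in time~\cite{ohta-int}. By H\"older's inequality, the $N'$-th root of the Jacobian with respect to $\m$ is concave for $N'\ge N$, and so is its logarithm. This gives $S_{N'}(\mu_s)\ge(1-s)S_{N'}(\mu_0)+sS_{N'}(\mu_1)$, which is $\CD^*(0,N)$. A general $K$ is a Hausdorff limit of such bodies. Along a subsequence the optimal plans converge to an optimal plan for $K$, and the inequality persists by upper semicontinuity.

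It remains to identify the perimeter of a set of finite volume. Since $|\nabla f|=h_K(\nabla f)$ a.e., lower semicontinuity shows that $\Per$ is at least the weighted anisotropic perimeter. For the converse we may assume that $0\in\Omega$. We multiply $1_E$ by a cutoff of a large ball, compose with $x\mapsto tx$ for $t<1$, and mollify. This gives a Lipschitz function $g$ on $\overline\Omega$, and we use $f=1-g$ in \eqref{eq:per}. As $w$ is log-concave, $w(x)\le(1+o(1))\,w(tx)$ as $t\to1$, uniformly on bounded sets. Hence the three operations increase the weighted anisotropic variation by an arbitrarily small amount. The two perimeters agree, and Theorem~\ref{th:main}(iv) applies.
\end{proof}

The next bound is the one found by Milman~\cite{milman15} for weighted Riemannian manifolds, where he proved that it is sharp. We deduce it from \eqref{eq:twosided} by the argument of Gromov used in that paper. For $\kappa>0$ and $D=\infty$, it is the L\'evy--Gromov inequality if $N<\infty$ and the Bakry--Ledoux inequality if $N=\infty$. The outer Minkowski content is at least $\Per$, so the bound holds for it too.

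\begin{corollary}\label{cor:lg}
Suppose that $\m(X)=1$ and $d\le D$, where $D<\infty$ or $\kappa>0$. Then, for $0<v<1$,
\[
I(v)\ge\inf\,\max\Big\{\frac v{\int_{-a}^0\cJ_\la\,ds},\ \frac{1-v}{\int_0^b\cJ_\la\,ds}\Big\}.
\]
The infimum is over $\la\in\R$ and $a,b>0$ with $a+b=D$, where $a=b=\infty$ if $D=\infty$.
\end{corollary}

\begin{proof}
Let $E$ be $(\la,\delta)$-critical. Put $b:=\sup d_E$ and $a:=\sup d_{X\setminus E}$, the latter in the reverse space. The supports of $\m|_E$ and $\m|_{X\setminus E}$ are closed and cover $X$, so any curve from the first to the second meets their intersection. Hence $a+b\le D$. By \eqref{eq:twosided},
\[
\m(E)\le\Per(E)\int_{-a}^0\cJ_{\la-\delta}\,ds,\qquad1-\m(E)\le\Per(E)\int_0^b\cJ_{\la+\delta}\,ds .
\]
Lemma~\ref{lem:ekeland} and a passage to the limit give these inequalities at every touching point $v$, with $v$, $I(v)$, $0$ in place of $\m(E)$, $\Per(E)$, $\delta$. The touching points are dense, and their slopes $\la$ are locally bounded by Theorem~\ref{th:main}(ii). A second passage to the limit gives the claim for every $v$.
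\end{proof}

We finish with the Laplacian comparison for isoperimetric regions, with the same constant on both sides. The continuity hypothesis is automatic in the cases listed in Theorem~\ref{th:main}(iii), in particular when $N<\infty$. The statement extends \cite[Thm.~1.2]{apps}.

\begin{theorem}\label{th:regions}
Let $E$ be an isoperimetric region of volume $v\in(0,\m(X))$, and suppose that $I$ is continuous at $v$. Then there is $\la\in\R$ such that $\Delta d_E\le H_\la(d_E)$ over $(0,R_\la)$ and, in the reverse space, $\Delta d_{X\setminus E}\le H_{-\la}(d_{X\setminus E})$ over $(0,R_{-\la})$.
\end{theorem}

\begin{proof}
We apply Ekeland's principle, with $z_0=E$ and $\delta=1/k$, to the functional
\[
\Per(F)+\Lambda_k(\m(F)-v)^2+\m(F\triangle E)/k
\]
on sets of finite measure. This gives a set $E_k$ where its value is at most $\Per(E)=I(v)$. By the continuity of $I$, we may choose $\Lambda_k$ so large that $\m(E_k\triangle E)\le1/k$. For large $k$ the set $E_k$ is $(\la_k,3/k)$-critical, with $\la_k:=2\Lambda_k(v-\m(E_k))$.

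Write $u:=d_E$ and $u_k:=d_{E_k}$. Since $E_k\to E$ in measure, $\limsup_ku_k\le u$. If $\la_k\to-\infty$ along a subsequence, then \eqref{eq:HK} gives $\m(\{u<s\}\setminus E)=0$ for every $s$, which is absurd. The same argument in the reverse space excludes $\la_k\to\infty$. So we may assume that $\la_k\to\la\in\R$, and that $u_k$ converges pointwise to a $1$-Lipschitz function $\tilde u\le u$.

We claim that $\tilde u=u$. Let $\alpha\in C^1(\R)$ be non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $f_k:=\alpha(ku_k)$ and $G_k:=k\alpha'(ku_k)\ge|\nabla f_k|$. By \eqref{eq:HK} we have $\|f_k-1_{X\setminus E}\|_1\to0$ and $\int G_k\dm\le\Per(E)+o(1)$. For $r>0$, property (P4) gives $\liminf_k\int_{\{u<r\}}G_k\dm\ge\Per(E)$. Therefore $\int_{\{u\ge r\}}G_k\dm\to0$.

Fix $T>0$. By Proposition~\ref{prop:adim}, $\Delta u_k\le C$ over $(0,T+1)$, with $C$ independent of $k$. Let $\beta\in C^1(\R)$ be bounded and non-decreasing, with bounded derivative, and zero exactly on $(-\infty,r]$. We apply \eqref{eq:triples} to $u_k$, with $\chi=1$, $f=u$ and
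\[
g(s,s'):=\alpha(ks)\,e^{-Cs}(T-s)_+^2\,\beta(s'-s).
\]
The terms with $\beta'$ have a non-positive sum, since $|\nabla u|\le1$. We obtain
\[
\int f_k\,(T-u_k)_+\,\beta(u-u_k)\dm\le C'\int_{\{u\ge r\}}G_k\dm\to0 .
\]
By Fatou's lemma, $u\le\tilde u+r$ a.e.\ on $\{\tilde u<T\}\setminus E$. Since $r$ and $T$ are arbitrary and $u=0$ a.e.\ on $E$, the claim follows.

By Theorem~\ref{th:HK}, inequality \eqref{eq:triples} holds for $u_k$ and $H_{\la_k+3/k}$. Dominated convergence gives it for $u$ and $H_\la$. The complement is treated in the same way, along a further subsequence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adg} L.~Ambrosio, S.~Di Marino and N.~Gigli, \emph{Perimeter as relaxed Minkowski content in metric measure spaces}, Nonlinear Anal. \textbf{153} (2017), 78--88.

\bibitem{ags} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below}, Invent. Math. \textbf{195} (2014), 289--391.

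\bibitem{am} L.~Ambrosio and A.~Mondino, \emph{Gaussian-type isoperimetric inequalities in $\RCD(K,\infty)$ probability spaces for positive $K$}, Rend. Lincei Mat. Appl. \textbf{27} (2016), 497--514.

\bibitem{ax} B.~Andrews and C.~Xiong, \emph{Gradient estimates via two-point functions for elliptic equations on manifolds}, Adv. Math. \textbf{349} (2019), 1151--1197.

\bibitem{apps} G.~Antonelli, E.~Pasqualetto, M.~Pozzetta and D.~Semola, \emph{Sharp isoperimetric comparison on non-collapsed spaces with lower Ricci bounds}, arXiv:2201.04916.

\bibitem{bs} K.~Bacher and K.-T.~Sturm, \emph{Localization and tensorization properties of the curvature-dimension condition for metric measure spaces}, J. Funct. Anal. \textbf{259} (2010), 28--56.

\bibitem{bp} C.~Bavard and P.~Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 479--490.

\bibitem{bayle} V.~Bayle, \emph{A differential inequality for the isoperimetric profile}, Int. Math. Res. Not. (2004), 311--342.

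\bibitem{cm} F.~Cavalletti and A.~Mondino, \emph{Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds}, Invent. Math. \textbf{208} (2017), 803--849.

\bibitem{ekeland} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

\bibitem{gigli} N.~Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. \textbf{236} (2015).

\bibitem{kuwert} E.~Kuwert, \emph{Note on the isoperimetric profile of a convex body}, Geometric analysis and nonlinear partial differential equations, Springer, 2003, 195--200.

\bibitem{lrv} G.~P.~Leonardi, M.~Ritor\'e and E.~Vernadakis, \emph{Isoperimetric inequalities in unbounded convex bodies}, Mem. Amer. Math. Soc. \textbf{276} (2022).

\bibitem{lv} J.~Lott and C.~Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. \textbf{169} (2009), 903--991.

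\bibitem{milman09} E.~Milman, \emph{On the role of convexity in isoperimetry, spectral gap and concentration}, Invent. Math. \textbf{177} (2009), 1--43.

\bibitem{milman15} E.~Milman, \emph{Sharp isoperimetric inequalities and model spaces for the curvature-dimension-diameter condition}, J. Eur. Math. Soc. \textbf{17} (2015), 1041--1078.

\bibitem{modica85} L.~Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 679--684.

\bibitem{modica87} L.~Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. \textbf{98} (1987), 123--142.

\bibitem{ms} A.~Mondino and D.~Semola, \emph{Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds}, arXiv:2107.12344.

\bibitem{ohta-int} S.~Ohta, \emph{Finsler interpolation inequalities}, Calc. Var. Partial Differential Equations \textbf{36} (2009), 211--249.

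\bibitem{ohta-needle} S.~Ohta, \emph{Needle decompositions and isoperimetric inequalities in Finsler geometry}, arXiv:1506.05876.

\bibitem{ohta-bl} S.~Ohta, \emph{A semigroup approach to Finsler geometry: Bakry--Ledoux's isoperimetric inequality}, arXiv:1602.00390.

\bibitem{rosales} C.~Rosales, \emph{On the anisotropic partitioning problem in Euclidean convex domains}, arXiv preprint, April 2025.

\bibitem{sz} P.~Sternberg and K.~Zumbrun, \emph{On the connectivity of boundaries of sets minimizing perimeter subject to a volume constraint}, Comm. Anal. Geom. \textbf{7} (1999), 199--220.

\bibitem{sturm} K.-T.~Sturm, \emph{On the geometry of metric measure spaces I, II}, Acta Math. \textbf{196} (2006), 65--131 and 133--177.

\bibitem{villani} C.~Villani, \emph{Optimal transport: old and new}, Springer, 2009.

\end{thebibliography}

\end{document}
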